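# The space of metrics with positive isotropic curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact family of metrics with positive isotropic curvature on a closed manifold of dimension $n\ge4$ can be deformed, through such metrics and compatibly with all isometries, to a family of locally conformally flat metrics. This determines the homotopy type of the space of such metrics whenever the fundamental group is virtually cyclic. On $S^n$ the space is weakly equivalent to $\mathrm{Diff}(S^n)/O(n+1)$, and on every spherical space form its moduli space is weakly contractible.

## 1. Introduction

A metric has *positive isotropic curvature* (PIC) if
$$I(e)=R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0$$
for every orthonormal four-frame $e$. Throughout, $M$ is closed and connected of dimension $n\ge4$, and $\mathrm{PIC}(M)$ is the space of PIC metrics with the $C^\infty$ topology. "Conformally flat" means locally conformally flat.

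### Previous results

It is now known when $\mathrm{PIC}(M)$ is nonempty. After the sphere theorem of Micallef and Moore [MM], dimension four was settled in [Ha, CZ1, CTZ]. Brendle [Br] treated $n\ge12$ in the absence of incompressible space forms. Huang [Hu] removed that hypothesis, showing that $M$ is a connected sum of quotients of $S^n$ and $S^{n-1}\times\mathbb R$. The restriction on $n$ came only from a pinching estimate, which Brendle and Tsiamis [BT] have now proved for all $n\ge5$; see also [Ch, Cho, CW].

Much less was known about the topology of $\mathrm{PIC}(M)$.

- B.-L. Chen and X.-T. Huang [CH] proved that the moduli space $\mathrm{PIC}(M)/\mathrm{Diff}(M)$ is path-connected for $S^4$ and certain other four-manifolds.
- For positive scalar curvature in dimension three, Marques [Ma] proved connectedness of the moduli space. Bamler and Kleiner [BK2] proved contractibility of the space of metrics.
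- Farrell, Gang, Knopf and Ontaneda [FGKO] treated families of $1/4$-pinched metrics on spheres, for which the normalized Ricci flow has no singularities.
- Haslhofer [Has] proved uniqueness and stability of singular Ricci flows in higher dimensions. He suggested that $\mathrm{PIC}(M)/\mathrm{Diff}(M)$ should always be empty or contractible.

### New results

Call a metric *standard* if it is locally isometric to a round $S^n$ or a round $S^{n-1}\times\mathbb R$, of any radius. Let $\mathrm{Std}(M)\subset\mathrm{PIC}(M)$ be the space of standard metrics.

**Theorem A.** *For every compact set $K\subset\mathrm{PIC}(M)$ there is a continuous map $H:K\times[0,1]\to\mathrm{PIC}(M)$ such that:*

1. *$H_0(g)=g$, and $H_1(g)$ is conformally flat.*
2. *If $\varphi\in\mathrm{Diff}(M)$ and $g,\varphi^*g\in K$, then $H_\tau(\varphi^*g)=\varphi^*H_\tau(g)$.*
3. *If $g$ is standard, then so is every $H_\tau(g)$.*

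**Theorem B.** *If $\pi_1(M)$ is finite or virtually $\mathbb Z$, then the inclusions*
$$\mathrm{Std}(M)\to\mathrm{PIC}(M),\qquad \mathrm{Std}(M)/\mathrm{Diff}(M)\to\mathrm{PIC}(M)/\mathrm{Diff}(M)$$
*are weak homotopy equivalences.*

**Corollary C.**

- (a) *If $\pi_1(M)$ is finite, then $\mathrm{PIC}(M)/\mathrm{Diff}(M)$ is empty or weakly contractible.*
- (b) *$\mathrm{PIC}(S^n)$ is weakly equivalent to $\mathrm{Diff}(S^n)/O(n+1)\simeq\mathrm{Diff}_\partial(D^n)$. For $n\ge5$ its components correspond to the group $\Theta_{n+1}$ of homotopy spheres, so $\mathrm{PIC}(S^6)$ has exactly $28$ components. The space $\mathrm{PIC}(S^4)$ is not contractible.*
- (c) *A smooth $S^n$-bundle over a CW complex has a fibrewise PIC metric if and only if it is the sphere bundle of a vector bundle.*
- (d) *The action of the isometry group of a closed simply connected PIC manifold is smoothly conjugate to a linear action on $S^n$.*
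- (e) *For every even $n\ge4$ there is a lens space $Y^{n-1}$ such that the moduli space of PIC metrics on $S^1\times Y$ has a noncontractible component.*

So Haslhofer's prediction holds, in the sense of weak contractibility, for finite fundamental groups, and it fails in general. For arbitrary $M$, Theorem A shows that conformally flat metrics carry all the homology of $\mathrm{PIC}(M)$ and of its moduli space. We do not prove the corresponding injectivity outside the cases of Theorem B.

### Method

From [BK2] we take the plan of rounding a family of singular Ricci flows and then arguing backwards in time, with special treatment of Bryant tips. The construction of the homotopy is different. We use no triangulation of the parameter space and no partial homotopies.

Instead we construct, on each time-slice, a homotopy that is *constant on the region of high curvature*. Such a homotopy is unaffected when necks pinch or reconnect as the parameters vary. To pass to an earlier time, we let different parts of a slice flow for different lengths of time and apply a local rounding operator. Every step commutes with isometries. This gives the results on moduli spaces and group actions, and it lets us avoid orbifolds by passing to a finite cover.

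## 2. Singular Ricci flows

We write $R$ for scalar curvature and $g_{\rm cyl}=dz^2+g_{S^{n-1}}$. The cylinder is conformal to $\mathbb R^n\setminus\{0\}$ via $y=e^z\omega$, where $\omega\in S^{n-1}$.

A *$\kappa$-solution* is a complete, nonflat, noncollapsed ancient Ricci flow of bounded curvature that is uniformly PIC and weakly PIC2. By [BN, BDNS], the simply connected ones are the shrinking cylinder, the Bryant soliton, the shrinking sphere, and Perelman's rotationally symmetric solution on $S^n$. A *model* is a rescaled time-slice of one of these. We use the following known facts [Br, CZ1, BN, BDNS].

**(M1)** Models are PIC and rotationally symmetric, hence conformally flat. Pointed models with $R=1$ at the base point form a compact set in the pointed smooth topology. Noncompact models have infinite volume. Compact models have positive Ricci curvature and flow to round points.

**(M2)** The Bryant soliton has the form $e^{2\psi(z)}g_{\rm cyl}$ with $\psi'>0$ and with its tip at $z=-\infty$. Its scalar curvature decreases strictly to $0$ as $z$ increases. The tip is the only critical point of $R$, and it is nondegenerate. Rescalings about points with $z\to\infty$ converge to the cylinder.

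A point $x$ of a Riemannian manifold $(N,g)$ is *$\varepsilon$-modelled* if $(N,R(x)g,x)$ is within $\varepsilon$ of a normalized pointed model, in $C^{[1/\varepsilon]}$ on the closed model ball of radius $1/\varepsilon$. If the model is the cylinder, $x$ is the *centre of an $\varepsilon$-neck*. As in [BDNS], a *tip* is a critical point of $R$ at which $\mathrm{Ric}>\frac{R}{2n}g$.

A *Ricci flow spacetime* [KL] is an $(n+1)$-manifold with a time function, a time vector field $\partial_t$, and metrics $g$ on the time-slices satisfying $\mathcal L_{\partial_t}g=-2\mathrm{Ric}$. We write $x[t]$ for the point reached from $x$ by following $\partial_t$ for time $t$. If this point exists, $x$ *survives* for time $t$.

We quote the following result.

**Theorem 2.1.** *Let $M$ be orientable with torsion-free fundamental group, and let $K\subset\mathrm{PIC}(M)$ be compact. Each $s\in K$ is the initial metric of a Ricci flow spacetime $\mathcal M^s$, and the following hold with constants independent of $s$.*

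- **(F1)** *All slices are PIC, $|\mathrm{Rm}|\le C_0R$, and the slices are empty for $t\ge T$. The sublevel sets of $R$ in $\mathcal M^s$ are compact.*
- **(F2)** *For every $\varepsilon>0$ there is $Q$ such that all points with $R\ge Q$ are $\varepsilon$-modelled.*
- **(F3)** *Every isometry between initial slices extends uniquely to an isometry of spacetimes.*
- **(F4)** *If $s_i\to s$, there are time-preserving diffeomorphisms $\Psi_i$ from open subsets of $\mathcal M^s$ to open subsets of $\mathcal M^{s_i}$, equal to the identity at time $0$. Their domains and images contain $\{R\le Q_i\}$ with $Q_i\to\infty$. Moreover $\Psi_i^*g\to g$ and $\Psi_i^*\partial_t\to\partial_t$ smoothly on compact sets.*

These spacetimes are the Kleiner–Lott limits of the flows with surgery of [Ha, CZ1, Br, BT]; see [KL, Appendix C], [Has, §1] and [Li, §6]. The pinching, noncollapsing and canonical neighbourhood constants depend on the initial metric only through bounds for its curvature, injectivity radius and isotropic curvature. They are therefore uniform on $K$. Statements (F3) and (F4) are Theorems 1.1 and 1.3 of [Has], which extend [BK1].

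Only simply connected models occur in (F2), for the following reason. Since $\pi_1(M)$ is torsion-free, $M$ has no nontrivial incompressible space forms, so the surgery constructions produce no quotient necks. Each component of a slice of a flow with surgery is a connected summand of $M$, so its fundamental group is torsion-free. This excludes the remaining quotient models, which are closed with finite fundamental group or are a punctured $\mathbb{RP}^n$.

Put $\mathcal M=\bigsqcup_{s\in K}\mathcal M^s$. The next lemma is the analogue of a result of [BK2].

**Lemma 2.2.** *The set $\mathcal M$ is a Hausdorff space with product charts $(s,y,t)$ in which the transition maps, $g$ and $\partial_t$ are smooth in $(y,t)$, with all derivatives continuous in $s$. Its time-zero part is $K\times M$. The sublevel sets of $R$ in $\mathcal M$ are compact.*

*Proof.* On each component of $\mathcal M^s$, the function $R$ attains its minimum. Since $\partial_tR=\Delta R+2|\mathrm{Ric}|^2$, it does so at time $0$. Hence $\mathcal M^s$ is connected.

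An *itinerary* starts at a point of $M$ with a basis of its tangent space and makes finitely many moves. Each move either follows $\partial_t$ for a prescribed positive or negative time, dragging the basis along, or follows a spatial geodesic with prescribed initial velocity in the current basis, transporting the basis in parallel. The endpoints of itineraries form an open and closed set, so they fill $\mathcal M^s$.

By (F4), an itinerary in $\mathcal M^s$ can also be followed in $\mathcal M^{s'}$ for $s'$ near $s$. Appending a short geodesic move and a short time move gives charts $c_{s'}(y,t)$. By continuous dependence for ODEs, $\Psi_i^{-1}\circ c_{s_i}\to c_s$ smoothly whenever $s_i\to s$. This gives the required compatibility of the charts.

It also shows that $x_i\to x$ exactly when $s_i\to s$ and $\Psi_i^{-1}(x_i)\to x$, so $\mathcal M$ is Hausdorff. Finally, finitely many charts covering $\{R\le Q+1\}\subset\mathcal M^s$ also cover $\{R\le Q\}$ in all nearby spacetimes, by (F4). As $K$ is compact, so are the sublevel sets. ∎

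A *continuous family* of tensors on slices is one whose spatial derivatives are all continuous in these charts. It is *natural* if it is preserved by all the isometries in (F3).

Let $v(x)$ be the volume of the component of the time-slice containing $x$. Use (F2) at high curvature and Lemma 2.2 elsewhere. This gives $C\ge1$ such that the scale-invariant estimates
$$|\partial_t(1/R)|\le C,\qquad v\ge C^{-1}R^{-n/2}\tag{2.1}$$
hold on $\mathcal M$. By (F1), an integral curve of $\partial_t$ continues, within $t\ge0$, as long as $R$ stays bounded on it.

**Lemma 2.3.** *Suppose $R(x_i)\to\infty$ and the slices, rescaled at $x_i$, converge to a pointed model. Then the rescaled flows converge forwards in time to the flow of that model, on every compact time interval on which that flow exists.*

*Proof.* Let $B$ bound $R$ for the model flow on the given interval, and suppose convergence holds up to time $t_1$. By (2.1), every compact set survives with $R\le4B$ for a further time $1/(4CB)$, once $i$ is large. By Shi's estimates, a subsequence converges on this longer interval to a complete flow of bounded curvature. By uniqueness [CZ2], the limit is the model flow. Repeat finitely many times. ∎

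## 3. Making a homotopy constant on a cap

Let $e$ be a $g$-orthonormal four-frame spanning $\Pi$, and let $u>0$. The conformal change formula gives
$$u^3I_{u^2g}(e/u)=u\,I_g(e)-2\operatorname{tr}_\Pi\nabla^2u-4\,\frac{|\nabla^\perp u|^2}{u},$$
where $\nabla^\perp u$ is the part of $\nabla u$ normal to $\Pi$. The right side is concave and homogeneous of degree one in the $2$-jet of $u$. Therefore:

**(3.1)** *The functions $u$ for which $u^2g$ is PIC form a convex cone.*

We call linear interpolation of $u$ *conformal interpolation*. Since $g_{\rm cyl}$ is PIC, there is also $c_n>0$ such that:

**(3.2)** *The metric $e^{2\psi}g_{\rm cyl}$ is PIC wherever $|\nabla\psi|+|\nabla^2\psi|<c_n$.*

Fix $\sigma=\sigma(n)>0$ sufficiently small compared with $c_n$. Let $D\subset D^+\subset D'$ be the closed balls in $\mathbb R^n$ given by $z\le0$, $z\le1$ and $z\le2$.

A path of metrics is *stationary* on a set if its value at each point of that set is constant. A path $h=(h_\tau)_{\tau\in[0,1]}$ of PIC metrics on $D'$ is *admissible* if:

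- $h_1$ is conformally flat;
- $h_0$ is conformal to $|dy|^2$, and $h_0=e^{2\psi}g_{\rm cyl}$ with $|\nabla\psi|+|\nabla^2\psi|\le\sigma$ on $\{0\le z\le1\}$.

We extend such a path by $h_\tau=h_0$ for $\tau\in[-1,0]$.

**Lemma 3.1.** *Let $\mathcal X$ be a compact $O(n)$-invariant set of admissible paths. Consider the triples $(h,a,\mu)\in\mathcal X\times[0,1]^2$ such that $a=1$ or $h$ is stationary on $D^+$. One can assign to each triple, continuously and $O(n)$-equivariantly, a path $(\hat h_\tau)_{\tau\in[-1,1]}$ of PIC metrics on $D'$ such that:*

1. *$\hat h_{-1}=h_0$, the metric $\hat h_1$ is conformally flat, and $\hat h=h$ outside $D^+$.*
2. *$\hat h=h$ if $a=0$ or $\mu=0$.*
3. *$\hat h$ is stationary on $D$ if $\mu=1$.*

*Proof.* All cutoff functions are radial, and all constants are chosen uniformly on $\mathcal X$. Continuity and equivariance will then be visible from the formulas. Fix a cutoff $\zeta$ that is supported in the interior of $D$ and equals $1$ near $0$.

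**Step 1: making the path stationary near the origin.** We construct PIC paths $h^\nu$, for $\nu\in[0,1]$, with $h^0=h$. They start at $h_0$, end at conformally flat metrics, and agree with $h$ outside $D$. They all equal $h$ if $h$ is stationary on $D$. Finally, $h^1$ is stationary on a ball $B_\varrho$ of uniform radius.

Let $E_\tau$ be the positive symmetric matrix with $E_\tau^*h_\tau(0)=h_0(0)$. There is a unique quadratic map $J_\tau(y)=E_\tau y+O(|y|^2)$ such that $J_\tau^*h_\tau$ and $h_0$ have the same $1$-jet at $0$. It is found by matching Christoffel symbols.

There is also a conformal germ $\vartheta:(\mathbb R^n,0,[h_0])\to(\mathbb R^n,0,[h_1])$ with $2$-jet $J_1$. Start with any conformal chart for $h_1$. Correct its derivative by a linear similarity, and correct the gradient of its conformal factor by a special conformal transformation. The germ is unique by Liouville's theorem. It is the inverse of a normalized developing map, so it depends continuously on $h$ on a ball of uniform size.

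Write
$$J_\tau+\tau(\vartheta-J_1)=E_\tau\circ(\mathrm{id}+N_\tau),\qquad N_\tau=O(|y|^2).$$
For small $\varrho_1$, the map $\mathrm{id}+\nu\zeta(y/\varrho_1)N_\tau$ is a diffeomorphism. Follow it by the time-$\nu$ flow of the vector field $\zeta(y)(\log E_\tau)y$, and call the composite $G^\nu_\tau$.

Pulling back by $G^\nu_\tau$ deforms $h$ to a path $\tilde h$ with $\tilde h_0=h_0$. Every $\tilde h_\tau$ has the same $1$-jet at $0$ as $h_0$, and $\tilde h_1$ is conformal to $|dy|^2$ near $0$.

For any $\epsilon>0$ there is a logarithmic cutoff $\xi$, supported in $B_\epsilon$ and equal to $1$ near $0$, with $|y||\nabla\xi|+|y|^2|\nabla^2\xi|\le\epsilon$. (This device is standard; compare [BH].) Continue the deformation by
$$\tilde h_\tau+\nu\,\xi\,(h_0-\tilde h_\tau),\qquad\nu\in[0,1].$$
At $y\in B_\epsilon$, the $2$-jet of this metric is within $O(\epsilon)$ of a convex combination of the $2$-jets of $\tilde h_\tau$ and $h_0$ at $0$. These two metrics have the same $1$-jet at $0$. So the curvature of the combination is the corresponding combination of their curvature tensors, which is uniformly PIC.

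Hence the deformed metric is PIC for small $\epsilon$. At $\tau=1$ the change is conformal. Concatenating the two deformations gives $h^\nu$.

**Step 2: moving $D$ into $B_\varrho$.** Let $m_L(y)=e^{-L}y$. We construct PIC metrics $k_c$ conformal to $|dy|^2$ and numbers $L(c)\ge0$, continuous in $c\in[0,1]$, such that:

- $k_0=h_0$ and $L(0)=0$;
- $m_{L(c)}^*k_c=h_0$ on $D$, and $k_c=h_0$ outside $D^+$;
- $k_1=h_0$ outside $B_{\varrho/2}$, and $m_{L(1)}(D)\subset B_\varrho$.

Fix a smooth nondecreasing function $b$ with $b=0$ on $(-\infty,0]$ and $b=1$ on $[1,\infty)$. Define $q_L$ by
$$q_L'(z)=1-b(z+L)+b(z),\qquad q_L(z)=z\ \text{ for }z\ge1.$$
Then $q_L(z)=z+L$ for $z\le-L$. Also $0\le q_L'\le1$, and $q_L''$ is bounded independently of $L$. Put
$$k^L=e^{2\psi(q_L(z),\omega)}g_{\rm cyl}.$$
On $\{z\le-L\}$ this is $(m_L)_*h_0$, so it is smooth at the origin. On $\{-L\le z\le1\}$ it is PIC by (3.2) and the choice of $\sigma$.

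Next write $h_0=u^2|dy|^2$ and put $u^*=u+\epsilon\,\zeta(2y/\varrho)/|y|$. For small $\epsilon$, the metric $(u^*)^2|dy|^2$ is PIC on the punctured ball. Where the cutoff equals $1$ this follows from (3.1), and elsewhere the perturbation is small.

Write this metric as $e^{2\psi^*}g_{\rm cyl}$. Then $\psi^*\to\log\epsilon$ smoothly as $z\to-\infty$. On $[-2L/3,-L/3]$, the functions $\psi^*$ and $\psi(q_L(z),\omega)$ differ by an amount bounded independently of $L$. Join them there by a cutoff whose derivatives are $O(1/L)$. For a large value $L=L_0$, (3.2) gives a PIC metric $k^*$ that equals $k^{L_0}$ for $z\le-2L_0/3$ and equals $h_0$ outside $B_{\varrho/2}$.

Let $k_c$ first run through $k^L$ for $0\le L\le L_0$. Then let it pass from $k^{L_0}$ to $k^*$ by conformal interpolation, with $L(c)=L_0$.

**Step 3: assembly.** Let $\varphi_L$ be the flow of a radial vector field that is supported in $D^+$ and equals $-y$ on $D$. Thus $\varphi_L=m_L$ on $D$. For $\mu=1$ set
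$$\hat h_\tau=\begin{cases}\varphi_{L(c)}^*k_c,\quad c=(1+\tau)a,&\tau\in[-1,0],\\[2pt] \varphi_{L(a)}^*\big(h^1_\tau+k_a-h_0\big),&\tau\in[0,1].\end{cases}$$
The support of $k_a-h_0$ and the set $m_{L(a)}(D)$ lie in a ball on which $h^1$ is stationary. This ball is $D^+$ if $a<1$ and $B_\varrho$ if $a=1$. So at each point the metric in parentheses has the $2$-jet of $h^1_\tau$ or of $k_a$. It is therefore PIC, and its Weyl tensor vanishes when $\tau=1$. Moreover $\hat h_\tau=h_0$ on $D$.

As $\mu$ decreases, undo the construction in three stages:

- for $\mu\in[2/3,1]$, replace $\varphi_L$ by $\varphi_{(3\mu-2)L}$;
- for $\mu\in[1/3,2/3]$, move each $k_c$ to $h_0$ by conformal interpolation;
- for $\mu\in[0,1/3]$, replace $h^1$ by $h^{3\mu}$.

Each stage preserves PIC and property 1. The result is $h$ when $\mu=0$. If $a=0$, then $h$ is stationary on $D^+$, and every stage is trivial. ∎

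## 4. A local rounding operator

**Proposition 4.1.** *There are $\eta>0$ and $\ell<1/\eta$, depending only on $n$, and a rule that assigns to each Riemannian $n$-manifold $(N,g)$ a conformally flat metric $g^\flat$ on its set of $\eta$-modelled points. It has the following properties.*

1. *The germ of $g^\flat$ at $x$ depends only on the ball $B(x,\ell R(x)^{-1/2})$. The rule commutes with isometries and scaling.*
2. *The rule is continuous under smooth local convergence of metrics.*
3. *$g^\flat=g$ for models and for closed standard manifolds.*

*Proof.* We construct a flat conformal structure and let $g^\flat$ be its representative with the volume density of $g$.

**Necks.** Hamilton [Ha, §C2] proves that, for some $\varepsilon_H(n)>0$, the middle of every $\varepsilon_H$-neck has a *normal parametrization* $(\omega,z)$ by a piece of the cylinder. This means the following:

- the cross-sections have constant mean curvature and are harmonically parametrized;
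- the volume between two cross-sections is $|S^{n-1}|\int\rho(z)^n\,dz$, where $\rho$ is the area radius;
- the unit normal of each cross-section is $L^2(g_{\rm cyl})$-orthogonal to the infinitesimal rotations.

Overlapping normal parametrizations differ by isometries of the cylinder. They are obtained from the implicit function theorem and an ODE, so they depend continuously on $g$.

Thus $[g_{\rm cyl}]$ defines a flat structure $\mathfrak c_1$ on the set of centres of $\varepsilon_H$-necks. For a warped product $dr^2+f(r)^2g_{S^{n-1}}$, the normal parametrization is given by $dz=dr/f$. In that case $\mathfrak c_1=[g]$.

**Caps.** Normalize the Bryant soliton so that $R=1$ at the tip and all points with $z\ge-4$ are centres of $\varepsilon_H/2$-necks. For a compact component of $N$, put $w=\operatorname{diam}\cdot(\max R)^{1/2}$. Put $w=\infty$ for a noncompact component.

By (M1), if $W$ is large and $\eta$ is small, every $\eta$-modelled point with $w\ge W$ is as close as we wish to a pointed cylinder or Bryant soliton. Such a point is therefore the centre of an $\varepsilon_H$-neck, or it lies in a region close to $\{z<-3\}$ in the soliton. By (M2), such a region contains a unique tip $p$, which depends continuously on $g$.

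For each tip $p$ with such an almost-Bryant neighbourhood, let $C_p$ be the ball about $p$ bounded by the normal cross-section whose area in $R(p)g$ equals that of $\{z=0\}$ in the soliton. Choose normal coordinates with $z=0$ on $\partial C_p$ and $z$ increasing outwards. They are unique up to $O(n)$.

Let $\square_g$ be the conformal Laplacian. Since $R>0$, we can solve
$$\square_gu_0=0,\quad u_0|_{\partial C_p}=1;\qquad\square_gu=0,\quad u|_{\partial C_p}=\omega\in\mathbb R^n,$$
and $u_0>0$. If $g$ is rotationally symmetric, conformal covariance gives $u/u_0=e^z\omega$.

In general, join $u/u_0$ to $e^z\omega$ by a fixed cutoff on $-2\le z\le-1$, and call the resulting map $F_p$. It is $C^1$-close to the corresponding map for the soliton, so it is a diffeomorphism from $C_p$ onto the unit ball. Define $\mathfrak c_2$ to be $F_p^*[|dy|^2]$ on each $C_p$ and $\mathfrak c_1$ elsewhere. This structure is flat, and it equals $[g]$ on models with $w\ge W$. Let $g_2\in\mathfrak c_2$ have the volume density of $g$. We now fix $W$, larger than the value of $w$ for a round sphere.

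**Components with $w\le3W$.** Let $g_1$ be a convex combination of $g$ and $g_2$, with coefficient a fixed continuous function of $w$. We take $g_1=g$ for $w\le3W/2$ and $g_1=g_2$ for $w\ge2W$. After decreasing $\eta$ and scaling, $g_1$ is as close as we wish to a compact family of conformally round spheres.

For the metric $g_1$, consider
$$\mathcal Df=\big((n-2)\nabla^2f+f\,\mathrm{Ric}\big)_{\text{trace-free}},$$
$$q(f)=\frac1{\mathrm{Vol}}\int\big(Rf^2+2(n-1)f\Delta f-n(n-1)|\nabla f|^2\big).$$
For $f>0$, the tensor $f^{-1}\mathcal Df$ is the trace-free Ricci tensor of $f^{-2}g_1$, and the integrand of $q$ is its scalar curvature. So if $g_1=u^2g_{S^n}$, then $\ker\mathcal D$ consists of the functions $u\,(a+b\cdot x)$, and on it $q=n(n-1)(a^2-|b|^2)$.

The operator $\mathcal D^*\mathcal D$ is elliptic. For metrics near our compact family, its first $n+2$ eigenvalues are separated from the rest of the spectrum. The corresponding eigenfunctions therefore span a continuously varying space, on which $q$ has signature $(1,n+1)$.

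Diagonalize $q$ on this space with respect to the $L^2$ inner product. Choose a $(-q)$-orthonormal basis $f=(f_1,\dots,f_{n+1})$ of the negative subspace. The map $F=f/|f|$ to $S^n$ is well defined up to $O(n+1)$. It is a conformal diffeomorphism when $g_1$ is conformally round, and hence a diffeomorphism for nearby metrics.

We use $F^*[g_{S^n}]$ when $w\le3W$ and $\mathfrak c_2$ when $w\ge2W$. On the overlap, $g_1$ is a conformally flat metric on a sphere, so it is conformally round [Ku] and the two definitions agree.

Each step uses only a ball of bounded radius at the curvature scale, and each is natural and continuous. Each returns $[g]$ in the cases listed in property 3. ∎

Fix a smooth function $\beta:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,2]$ and $\beta=1$ on $[3,\infty)$. For $r>0$, call a PIC metric *$r$-controlled* if all its points with $R\ge r$ are $\eta$-modelled. For such a metric put
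$$\mathcal Rg=g+\beta(R/r)\,(g^\flat-g).$$
This metric is conformally flat on $\{R>3r\}$.

By (M1) and Proposition 4.1, $g^\flat-g$ tends to zero in $C^2$ at the curvature scale as $\eta\to0$. At that scale the derivatives of $\beta(R/r)$ are bounded independently of $r$, and models are uniformly PIC. We can therefore fix $\eta=\eta(n)$ so that *$\mathcal Rg$ is PIC for every $r$-controlled metric $g$*.

## 5. Proof of Theorem A

### 5.1. Reduction to the torsion-free case

We may assume $K\ne\emptyset$. By the classification [CTZ, Hu, BT], $\pi_1(M)$ is virtually free. This is our only use of the classification, and it is unnecessary under the hypothesis of Theorem B.

Choose a characteristic torsion-free subgroup of finite index whose associated cover is orientable. Every diffeomorphism of $M$ lifts to this cover. If Theorem A holds for the lifted metrics, property 2 makes the homotopy invariant under deck transformations, and it descends with all three properties. So we may assume that Theorem 2.1 applies.

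### 5.2. Constants

With $C$ as in (2.1), put $\alpha=1/(10C)$ and $\delta=\alpha/(4n)$. The number $\alpha$ will be our time step. During a time $\alpha$, the quantity $1/R$ changes by at most $1/10$, so points with $R\le2$ survive. On a shrinking cylinder, $\partial_t(1/R)=-2/(n-1)$. Hence:

**(5.1)** *A cylinder with $1-4\delta\le R\le2$ has $R>1$ after time $\alpha$.*

We now choose, in this order, a large $\Lambda$, a large $V$, a small $r$, and a large factor by which we parabolically rescale all the flows. Each choice depends on the previous ones.

After rescaling, $R<r$ at time $0$. Every point with $R\ge r$ is $\varepsilon$-modelled, with $\varepsilon$ as small as we wish in terms of $\Lambda$, $V$ and $r$. In particular,
$$g'=\mathcal Rg$$
is a natural continuous family of PIC metrics, equal to $g$ at time $0$. Let $X_t$ be the union of the time-$t$ slices of all the $\mathcal M^s$. The following facts hold on each $X_t$.

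**(G1) Small components.** Put $r_V=(4CV)^{-2/n}$ and require $4r<r_V$. If $v(x)\le4V$, then $R(x)\ge r_V$ by (2.1).

If also $R(x)\le10\Lambda$, the component of $x$ is compact and close to a compact model. This follows from (M1), because noncompact models have infinite volume. The function $v$ is lower semicontinuous, and compact components persist as $s$ varies. So $\min(v,4V)$ is continuous on $\{R\le10\Lambda\}$.

If $v(x)\le4V$ and $R(x)\le2$, the whole component survives for time $\alpha$. Indeed, $R$ stays below $3$ at $x$, whereas a compact model becomes singular everywhere at once, so Lemma 2.3 applies. Since $R\ge r_V$ on the evolving component,
$$v(x[\alpha])\le e^{-r_V\alpha}v(x).$$
Fix numbers $V<V'<V''=\min(2,e^{r_V\alpha})\,V$.

**(G2) Large components.** By (M1), every point with $\frac12\le R\le10\Lambda$ and $v\ge V/2$ is close to a pointed cylinder or Bryant soliton. The accuracy may be prescribed after $\Lambda$. Let
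$$\mathcal P=\{\text{tips }p:\ v(p)>V/2,\ \tfrac34<R(p)<4\Lambda\}.$$
For $p\in\mathcal P$, let $\Omega_p$ be the component of $\{R>\frac12\}$ in its slice that contains $p$. By (M2), $p$ is the only tip in $\Omega_p$, and it is the nondegenerate maximum of $R$ there. By Lemma 2.3, $\overline\Omega_p$ survives for time $\alpha$.

Fix smooth nondecreasing functions $b_1,b_2,b_3$ that pass from $0$ to $1$ on the intervals
$$[V',V''],\qquad[1-2\delta,\,1-\delta],\qquad[\Lambda,2\Lambda],$$
respectively. The function $b_2$ is chosen before $\Lambda$. On $\{R>\frac12,\ v>V/2\}$ define
$$\chi=b_3(R(p))\ \text{ on }\Omega_p\ \ (p\in\mathcal P),\qquad\chi=1\ \text{ elsewhere}.$$
This function is locally constant in each slice.

It is also continuous on $\{R>\frac78,\ v>V/2\}\subset X_t$. Indeed, nondegenerate tips persist as $s$ varies. Conversely, suppose that $x_i\to x$ in this set, with $x_i\in\Omega_{p_i}$ and $R(p_i)\le2\Lambda$. By Lemma 2.2, the $p_i$ subconverge to some $p\in\mathcal P$, and $x\in\Omega_p$.

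**(G3) Necks.** Suppose $1-2\delta\le R(x)\le2$, $v(x)>V/2$ and $\chi(x)>0$. Then the flow near $x$, for the next time $\alpha$, is arbitrarily close to a shrinking cylinder if $\Lambda$ is large.

To see this, apply (G2). If the model at $x$ were a Bryant soliton with tip curvature at most $\Lambda/2$, we would have $\chi(x)=0$. So the model is a cylinder, or a Bryant soliton based far from its tip. Now use (M2) and Lemma 2.3.

**(G4) Cap charts.** The set
$$\mathcal P_0=\{p\in\mathcal P:\ v(p)\ge V,\ \tfrac78\le R(p)\le3\Lambda\}$$
is compact. Fix $z_*\ge0$ such that $|\psi'|+|\psi''|\le\sigma/2$ on the Bryant soliton for $z\ge z_*$.

For $p\in\mathcal P_0$, consider the soliton with tip curvature $R(p)$. Let $z_p$ be the larger of $z_*$ and the height of its level set $\{R=1-\delta/4\}$. If there is no such level sphere, put $z_p=z_*$.

Continue $F_p$ along the neck by $e^z\omega$, and use $y=e^{-z_p}F_p$ as a chart. It defines balls $D_p\subset D_p^+\subset D_p'$. The chart is unique up to $O(n)$ and can locally be chosen continuously in $p$. For small $r$ we have $g'=g^\flat$ on $D'_p$. By (G2) and (M2):

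- The balls $D_p'$ are pairwise disjoint. On each of them, $g'$ satisfies the condition imposed on $h_0$ in Section 3.
- The set $\{R\ge1\}\cap(\Omega_p\cup D_p')$ lies in $D_p$. It is empty if $R(p)<1$.
- If $R(p)\ge2\Lambda$, then $D_p^+\subset\Omega_p\cap\{R\ge1-\delta/2\}$.

The last statement holds for large $\Lambda$ because $R(z+1)/R(z)\to1$ on the soliton as $z\to\infty$.

### 5.3. The induction

Define the *thin part* to be
$$A=\{R\ge1\}\cup\{v\le V\}.$$
A *good homotopy at time $t$* is a natural continuous family $(h_\tau)_{\tau\in[0,1]}$ of PIC metrics on the slices of $X_t$ such that:

- $h_0=g'$, and $h_1$ is conformally flat;
- $h$ is stationary on $A$;
- if $s$ is standard, then every $h_\tau$ is standard on the slice of $\mathcal M^s$.

For large $t$, the set $X_t$ is empty, so a good homotopy exists. A good homotopy at time $0$ proves Theorem A, once the rescaling is undone. It therefore suffices to prove the following.

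**Proposition 5.1.** *Let $t\ge0$. If there is a good homotopy at time $t+\alpha$, then there is one at time $t$.*

Define a function on $X_t$ by
$$\theta=\alpha\,b_1(v)\,\big(1-b_2(R)\chi\big).$$
The factors $b_1$ and $b_2$ make this meaningful where $\chi$ is undefined. The function $\theta$ vanishes on $\{R\ge2\Lambda\}$. By (G1) and (G2), it is a continuous family of smooth functions, and its support survives for time $\alpha$.

For $\lambda\in[0,1]$, define a metric $g^\lambda$ on the slices of $X_t$ as follows. Its value at $x$ is the metric $g$ at the point $x[\lambda\theta(x)]$, pulled back by the flow of $\partial_t$ for the fixed time $\lambda\theta(x)$. In coordinates that are constant along $\partial_t$,
$$g^\lambda_{ij}(x)=g_{ij}\big(x,\ t+\lambda\theta(x)\big).$$

**Lemma 5.2.** *Each $g^\lambda$ is PIC and $r$-controlled. At every point $x$, one of the following holds.*

1. *$R(x)<1-\delta/2$ and $R(x[\alpha])>1$, and $g^\lambda$ has scalar curvature greater than $\frac12$ at $x$.*
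2. *The function $\theta$ is constant near $x$ in its slice. Near $x$, the metrics $g^\lambda$ and $\mathcal Rg^\lambda$ are the pull-backs of $g$ and $g'$ under the flow for time $\lambda\theta(x)$.*

*Proof.* Work in one slice. The function $\theta$ is locally constant outside the closed set
$$S=\{1-2\delta\le R\le1-\delta,\ v>V/2,\ \chi>0\}.$$
By (G3), each point of $S$ is the centre of a neck whose accuracy improves without bound as $\Lambda\to\infty$. On this neck, $v$ and $\chi$ are constant and $R$ is smoothly close to a constant. Since $b_2$ was fixed before $\Lambda$, the function $\theta$ is also smoothly close to a constant. So $g^\lambda$ is close on this neck to a cylinder of scalar curvature between $\frac34$ and $2$.

Let $C'$ be any constant fixed before $\Lambda$. It follows that $g^\lambda$ is PIC and $\eta$-modelled at all points within $g^\lambda$-distance $C'$ of $S$. By (5.1), these points satisfy alternative 1.

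Let $x$ be any other point, and put $x'=x[\lambda\theta(x)]$. Let $U$ be the component of the complement of $S$ containing $x$. The flow for time $\lambda\theta(x)$ embeds $(U,g^\lambda)$ isometrically in the slice of $x'$. Hence $g^\lambda$ is PIC at $x$, and alternative 2 holds if $R(x')<r$.

Suppose $R(x')\ge r$, and let $B=B(x',2\eta^{-1}R(x')^{-1/2})$. By (M1), we have $R\le C_\eta R(x')$ on $B$. Take $C'=2\eta^{-1}(2C_\eta)^{1/2}$. We claim that the image of $U$ contains $B$.

Otherwise, some radial geodesic of $B$ leaves the image. Lift it to $U$ up to its first exit time. The lift cannot escape to infinity: either $\lambda\theta(x)=0$ and the embedding is the inclusion, or $U$ lies in the compact set $\{R\le2\Lambda\}$. So the lift ends at a point of $S$. The image of that point has $R\ge\frac12$, whence $R(x')\ge1/(2C_\eta)$. The lift then has length at most $C'$, contrary to the choice of $x$.

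This proves the claim. So $x$ is $\eta$-modelled for $g^\lambda$, and alternative 2 follows from the locality in Proposition 4.1. ∎

*Proof of Proposition 5.1.* Let $h$ be a good homotopy at time $t+\alpha$, and let $\Phi(x)=x[\alpha]$.

**Step 1: transport to time $t$.** The tensors $h_\tau-g'$ are supported in the compact set $\{R\le1,\ v\ge V\}\subset X_{t+\alpha}$. This set flows back to a compact set $Z\subset X_t$.

We claim that $\theta=\alpha$ on $Z$. Let $x\in Z$, so that $R(x)<2$. By (G1), $v(x)\ge V''$, so $b_1(v(x))=1$. If $b_2(R)\chi$ were positive at $x$, then (G3) and (5.1) would give $R(x[\alpha])>1$, which is false. This proves the claim.

Alternative 1 of Lemma 5.2 is also impossible on $Z$. Therefore $\mathcal Rg^1=\Phi^*g'$ near each point of $Z$ in its slice.

Let $\bar h$ be the concatenation of the two paths
$$\mathcal Rg^\lambda\quad(0\le\lambda\le1),\qquad\quad\mathcal Rg^1+\Phi^*(h_\tau-g')\quad(0\le\tau\le1).$$
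The last term is supported in $Z$ and is extended by zero. This is a natural continuous family starting at $g'$. Along the second path, the metric equals $\Phi^*h_\tau$ near points of $Z$ and $\mathcal Rg^1$ near all other points. So all these metrics are PIC.

The final metric is conformally flat near points of $Z$. At a point $x\notin Z$, it suffices to show that $g^1$ has scalar curvature greater than $3r$. If this failed, alternative 2 would hold with $R(x[\theta(x)])\le3r$. By (2.1), $x$ would survive for time $\alpha$ with $R(x[\alpha])\le4r<r_V$. Then $v(x[\alpha])>4V$, so $x\in Z$, a contradiction.

Finally, $\bar h$ is stationary on
$$A'=\{v\le V'\}\cup\{R\ge1-\delta/2,\ v>V/2,\ \chi=1\}.$$
Indeed, $\theta=0$ on $A'$, so $A'$ is disjoint from $Z$. On the first set, $\theta$ vanishes on entire components. On the second, alternative 2 holds. In both cases $\mathcal Rg^\lambda=g'$.

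**Step 2: the remaining caps.** Choose continuous functions $a,\mu:\mathcal P_0\to[0,1]$, depending only on $R(p)$ and $\min(v(p),4V)$, such that:

- $a=1$ if $R(p)\le2\Lambda$ and $v(p)\ge V'$;
- $a=0$ if $R(p)\ge5\Lambda/2$ or $v(p)\le(V+V')/2$;
- $\mu=1$ if $R(p)\ge1$, and $\mu=0$ if $R(p)\le15/16$.

Read in the charts of (G4), the restrictions of $\bar h$ form a compact $O(n)$-invariant set of admissible paths. If $a(p)<1$, then $D_p^+\subset A'$ by (G4), so $\bar h$ is stationary on $D_p^+$.

We may therefore apply Lemma 3.1 on every $D'_p$, with parameters $a(p)$ and $\mu(p)$. Outside these balls we keep $\bar h$, extended as a constant path for $\tau\in[-1,0]$.

By equivariance, the result does not depend on the choice of charts, and it is natural. The modification is trivial near the frontier of $\mathcal P_0$ in $\mathcal P$, so the result is a continuous family. It consists of PIC metrics, starts at $g'$, and ends at a conformally flat metric.

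We check that it is stationary at every $x\in A$.

- Suppose $v(x)\le V$. Then $x\in A'$, and its component has not been modified.
- Suppose $v(x)>V$, $R(x)\ge1$ and $x\in D_p'$ for some $p\in\mathcal P_0$. By (G4), $x\in D_p$ and $\mu(p)=1$. Property 3 of Lemma 3.1 applies.
- Suppose $v(x)>V$, $R(x)\ge1$ and $x$ lies in no $D_p'$. By (G4), $x$ lies in no $\Omega_p$ with $R(p)\le3\Lambda$. So $\chi(x)=1$ and $x\in A'$, and nothing has been modified at $x$.

If $s$ is standard, each nonempty slice of $\mathcal M^s$ is connected and standard, and it contains no point of $\mathcal P$. So $\theta$ is constant on the slice, $\mathcal Rg^\lambda=g^\lambda$ is standard, and $Z$ contains all of the slice or none of it. Step 2 changes nothing there. The new path is therefore standard on this slice.

After reparametrization, we have a good homotopy at time $t$. This proves Proposition 5.1, and with it Theorem A. ∎

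## 6. Proofs of Theorem B and Corollary C

*Proof of Theorem B.* We first assign to each conformally flat PIC metric $h$ a standard metric $\gamma(h)$ in its conformal class. The assignment will be continuous and $\mathrm{Diff}(M)$-equivariant, and $\gamma(h)$ will be a constant multiple of $h$ when $h$ is standard.

Suppose $\pi_1(M)$ is finite. The developing map identifies the universal cover conformally with $S^n$ [Ku]. The lifted volume measure of $h$ has a unique conformal barycentre, which depends continuously on the measure [DE]. Equivalently, the conformal class contains a unique metric of curvature one for which this measure has centre of mass zero. By uniqueness, this metric is invariant under deck transformations. It descends to $\gamma(h)$.

Suppose $\pi_1(M)$ is virtually $\mathbb Z$. A closed conformally flat manifold with virtually nilpotent holonomy is finitely covered by a sphere, a flat torus or a Hopf manifold [Go]. Here it must be a Hopf manifold, so the developing map is a diffeomorphism onto $S^n$ minus two points. These are the fixed points of the loxodromic holonomy of any element of infinite order, so they vary continuously. Every conformal automorphism of their complement preserves the cylindrical metric of radius one. This metric descends to $\gamma(h)$.

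Given a compact set $K$, follow the homotopy of Theorem A by conformal interpolation from $H_1(g)$ to $\gamma(H_1(g))$. By (3.1), this is a homotopy in $\mathrm{PIC}(M)$. It ends in $\mathrm{Std}(M)$ and still has properties 2 and 3.

Apply this to the image of any map $(D^k,\partial D^k)\to(\mathrm{PIC}(M),\mathrm{Std}(M))$. The map is deformed, as a map of pairs, into $\mathrm{Std}(M)$. This proves the first equivalence.

For the second, recall that $\mathrm{PIC}(M)$ is completely metrizable and that the projection to the moduli space is open. The moduli space is Hausdorff, because the action of $\mathrm{Diff}(M)$ is proper. Hence every compact subset $\bar K$ of the moduli space is the image of a compact set $K\subset\mathrm{PIC}(M)$ [Bo, IX, §2.10].

By property 2, our homotopy descends to $\bar K\times[0,1]$. It is continuous there, since $K\times[0,1]\to\bar K\times[0,1]$ is a quotient map. The same argument with pairs now applies. ∎

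*Proof of Corollary C.*

(a) Diffeomorphic spherical space forms of curvature one are isometric [dR]. So $\mathrm{Std}(M)/\mathrm{Diff}(M)$ is empty or a half-line.

(b) The metrics of curvature one on $S^n$ form the orbit $\mathrm{Diff}(S^n)/O(n+1)$, which is classically equivalent to $\mathrm{Diff}_\partial(D^n)$. For $n\ge5$, we have $\pi_0\mathrm{Diff}_\partial(D^n)\cong\Theta_{n+1}$ [Ce]. For $n=4$, this space is not contractible [Wa].

(c) The associated bundle of fibrewise round metrics includes into the bundle of fibrewise PIC metrics by a weak equivalence on each fibre. Over a CW complex, one therefore has a section if and only if the other does. A section of the first, normalized to curvature one, is a reduction of the structure group to $O(n+1)$.

(d) Apply the homotopy in the proof of Theorem B to $K=\{g\}$. By property 2, it ends at a round metric invariant under $\mathrm{Isom}(g)$.

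(e) Let $n=2m$, let $p>m^2+m$ be prime, and put $\zeta=e^{2\pi i/p}$. Let $\Gamma$ be generated by $\operatorname{diag}(\zeta,\zeta^2,\dots,\zeta^m)$, and put $Y=S^{n-1}/\Gamma$. The only units modulo $p$ that permute $\{\pm1,\dots,\pm m\}$ are $\pm1$. So $\mathrm{Isom}(Y)=\mathbb T\rtimes\mathbb Z_2$, where $\mathbb T$ is an $m$-torus and $\mathbb Z_2$ acts by inversion.

Every standard metric on $S^1\times Y$ is the mapping torus of an isometry of a lens space. Consider those with fibre homothetic to $Y$ and monodromy in $\mathbb T$. They form an open and closed subset of $\mathrm{Std}/\mathrm{Diff}$, since the holonomy varies continuously and representations of a finite group are rigid.

Such a metric is determined up to isometry by its radius, its length, and its monodromy up to conjugation and inversion. This component is therefore $(0,\infty)^2\times(\mathbb T/\pm1)$. Its second rational homology is $\Lambda^2\mathbb Q^m\ne0$. Now apply Theorem B. ∎
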